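\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{propo}[equation]{Proposition}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{approxtheo}[equation]{Approximation theorem}
\newtheorem{bundletheo}[equation]{Algebraic bundle theorem}
\newtheorem{finitetheo}[equation]{Finiteness theorem}
\newtheorem{periodtheo}[equation]{Periodicity theorem}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\str}{\mathrm{str}}
\newcommand{\im}{\operatorname{im}}
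\newcommand{\minus}{\smallsetminus}
\newcommand{\from}{\colon}

\begin{document}

\title{Stratified-algebraic vector bundles\\ and Stiefel--Whitney classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A stratified-algebraic vector bundle over a real algebraic variety consists of
algebraic bundles over algebraic strata, attached to one another continuously.
We show that a real, complex or quaternionic vector bundle of constant rank over
a compact variety admits such a structure if and only if its Stiefel--Whitney
classes are algebraic. This determines the corresponding stratified $K$-theory.
It proves the finiteness conjecture of Kucharz and Kurdyka, with the best
possible exponent, and it gives Bott periodicity from degree $9$ on. We also
show that a map into a sphere is a uniform limit of stratified-regular maps if
and only if it pulls the mod $2$ generator back to an algebraic class.

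\emph{AMS SC}:
14P25 (Topology of real algebraic varieties);
55R55 (Fiberings with singularities);
19L99 (Topological $K$-theory);
11E81 (Algebraic theory of quadratic forms).
\end{abstract}

\section{Introduction}
\label{sec:intro}

A stratified bundle is assembled from ordinary bundles, one over each stratum.
Baues and Ferrario \cite{BF1} developed this notion in order to obtain a
$K$-theory of stratified spaces \cite{BF2}. Their bundle theorem says that
attaching fibres by isomorphisms produces an ordinary bundle, and that every
ordinary bundle arises in this way. In topology, then, a stratification places
no condition on a bundle.

This changes when the base is a real algebraic variety and the bundles over the
strata have to be algebraic. One obtains the stratified-algebraic vector bundles
of Kucharz and Kurdyka \cite{KK1}, which lie strictly between algebraic and
topological bundles. The basic problem is to decide which topological bundles
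occur, and so to compare the resulting stratified $K$-theory with that of Atiyah
and Hirzebruch. We solve this problem for bundles of constant rank over all
compact varieties, singular or not.

The \emph{algebraic bundle theorem} \ref{theo:bundle} states that a bundle occurs
exactly when its Stiefel--Whitney classes are algebraic. There is no further
obstruction, either integral or unstable. The \emph{finiteness theorem}
\ref{theo:finite} deduces that stratified $K$-theory has finite $2$-power index
in topological $K$-theory. Finiteness was conjectured in \cite{KK1} and proved in
\cite{KK2} for varieties of dimension at most $8$. The \emph{periodicity theorem}
\ref{theo:period} shows that the two theories agree in degrees $-n$ with
$n\geq 9$. All three follow from the \emph{approximation theorem}
\ref{theo:approx} for maps into Grassmannians, which holds for maps into spheres
as well.

The proof has three steps. If the characteristic classes are algebraic, the
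classifying map can be approximated by a regular map on a cover of odd degree.
Closeness to the given map can be expressed as isotropy of one or two quadratic
forms over the function field, and isotropy descends along extensions of odd
degree. This yields a rational approximation on every irreducible subvariety.
Finally these approximations are attached stratum by stratum. The first and last
steps adapt known methods, which are credited where they are used. The descent
is the new step.

The paper has three parts. Sections \ref{sec:maps} and \ref{sec:classes} fix the
definitions and recall known facts. Sections \ref{sec:approx}, \ref{sec:bundle}
and \ref{sec:K} state the main theorems and reduce them to three propositions.
These are proved in sections \ref{sec:odd}, \ref{sec:descent} and
\ref{sec:attach}, one for each step above. The examples in section
\ref{sec:examples} show that the numerical bounds cannot be improved.

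\section{Stratified-regular maps}
\label{sec:maps}

A \emph{variety} is an algebraic subset of some $\R^N$, and regular maps are
understood as in \cite{BCR}. A \emph{subvariety} is a Zariski closed subset. The
words compact, dense and continuous refer to the Euclidean topology. Nonsingular
varieties are taken to have pure dimension. Their irreducible components are
disjoint, and in an irreducible nonsingular variety every nonempty Zariski open
subset is dense.

The function field $\R(Z)$ of an irreducible variety $Z$ is formally real. A
regular map $Z'\to Z$ of irreducible varieties has \emph{odd degree} if its image
is Zariski dense and $[\R(Z'):\R(Z)]$ is finite and odd. A \emph{resolution} of a
compact irreducible variety $Z$ is a birational regular map $\tilde Z\to Z$ with
$\tilde Z$ compact, irreducible and nonsingular. Resolutions exist by Hironaka
\cite{Hi}.

\begin{defi}
A map $h\from X\to Y$ of varieties is \emph{stratified-regular} if it is
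continuous and there is a filtration by subvarieties
\[
\emptyset=X_{-1}\subset X_0\subset\dots\subset X_m=X
\]
such that $h$ is regular on each stratum $X_i\minus X_{i-1}$.
\end{defi}

By Noetherian induction, a continuous map is stratified-regular if and only if
every irreducible subvariety of $X$ has a nonempty Zariski open subset on which
the map is regular. Hence these maps are closed under restriction, products and
composition. They are also called hereditarily rational \cite{KN} or regulous
\cite{FHMM}. We need the following result of Koll\'ar and Nowak
\cite[Theorem 10]{KN}.

\begin{theo}\label{theo:KN}
A stratified-regular function on a subvariety of $X$ extends to a
stratified-regular function on $X$.
\end{theo}

Let $\F$ be $\R$, $\C$ or $\HH$, and put $d=\dim_\R\F$. Scalars act on the right,
and $^*$ denotes the conjugate transpose. The Grassmannian $G_k(\F^n)$ is the
variety of hermitian idempotent $n\times n$ matrices of rank $k$. Its
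tautological bundle $\gamma$ has fibre $\im P$ over $P$. We use the operator norm
on matrices. For $P,Q\in G_k(\F^n)$ with $k\geq1$,
\begin{equation}\label{eq:distance}
|P-Q|=\max\{\,|v-Qv| : v\in\im P,\ |v|=1\,\}.
\end{equation}

Throughout the rest of the paper $Y$ denotes either a Grassmannian $G_k(\F^n)$
with $1\leq k\leq n$, or a unit sphere $S^p$ with $p\geq1$. We write $E$ for the
ambient normed space, which is the space of all $n\times n$ matrices in the first
case and $\R^{p+1}$ in the second.

\begin{defi}
A \emph{stratified-algebraic $\F$-vector bundle} of rank $k$ over $X$ is a bundle
$h^*\gamma\subset X\times\F^n$, where $h\from X\to G_k(\F^n)$ is
stratified-regular. Morphisms are bundle maps given by stratified-regular
matrices. A topological bundle \emph{admits a stratified-algebraic structure} if
it is isomorphic to such a bundle.
\end{defi}

Equivalently, a stratified-algebraic bundle is a topological subbundle of
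$X\times\F^n$ which is algebraic over each stratum of some filtration by
subvarieties \cite{KK1}. All bundles in this paper have constant rank.

\begin{remark}
Triangulate a compact variety $X$ so that the $X_i$ are subcomplexes. Then $X$ is
a stratified space in the sense of \cite{BF1}, with attached pairs
$(X_i,X_{i-1})$. A stratified-algebraic bundle is thus a stratified bundle in
their sense, whose structure category is the groupoid $GL_k(\F)$ and whose strata
are algebraic bundles. The theory of \cite{BF1,BF2} also allows the rank to jump
between strata. We do not treat that case.
\end{remark}

\section{Algebraic classes}
\label{sec:classes}

Homology and cohomology have coefficients in $\Z/2$. Let $M$ be a compact
nonsingular variety. The fundamental classes of its subvarieties span a graded
subgroup $H_*^\alg(M)$ of $H_*(M)$, whose Poincar\'e dual is denoted by
$H^*_\alg(M)$. The following facts about compact nonsingular varieties are
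classical; see \cite{BH}, \cite[Chapter 2]{AK} and \cite[Chapters 11, 12]{BCR}.

\begin{enumerate}
\item[(A1)] Algebraic homology classes are preserved by cross products and by
push-forward along regular maps. The group $H_*^\alg(M)$ is spanned by the
classes $\varphi_*[N]$, with $N$ compact nonsingular and $\varphi\from N\to M$
regular.
\item[(A2)] $H^*_\alg(M)$ is a subring, and it is preserved by pull-back along
regular maps.
\item[(A3)] The Stiefel--Whitney classes of an algebraic vector bundle, such as
the tangent bundle, are algebraic.
\item[(A4)] Every class in $H^{\dim M}(M)$ is algebraic, being dual to a finite
set of points.
\end{enumerate}

By the Stiefel--Whitney classes of an $\F$-vector bundle we mean those of the
underlying real bundle. They vanish in degrees not divisible by $d$. The ring
$H^*(G_k(\F^n))$ is generated by the Stiefel--Whitney classes of $\gamma$.
Therefore, for Grassmannians as well as spheres,
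\begin{equation}\label{eq:Yalg}
H^*(Y)=H^*_\alg(Y).
\end{equation}

\begin{defi}
Let $X$ be any compact variety. A class $u\in H^*(X)$ is \emph{algebraic} if
$\varphi^*u\in H^*_\alg(M)$ for every regular map $\varphi\from M\to X$ from a
compact nonsingular variety.
\end{defi}

The algebraic classes form a graded subring of $H^*(X)$. If $X$ is nonsingular,
this subring is $H^*_\alg(X)$, by (A2).

\section{The approximation theorem}
\label{sec:approx}

\begin{approxtheo}\label{theo:approx}
Let $X$ be a compact variety, let $Y$ be a Grassmannian or a sphere, and let
$f\from X\to Y$ be continuous. The following conditions are equivalent.
\begin{enumerate}
\item[\rm(a)] $f$ is a uniform limit of stratified-regular maps $X\to Y$.
\item[\rm(b)] $f$ is homotopic to a stratified-regular map.
\item[\rm(c)] Every class in $f^*H^*(Y)$ is algebraic.
\item[\rm(d)] Every irreducible subvariety $Z\subset X$ has a resolution
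$\sigma\from\tilde Z\to Z$ such that
$(f\sigma)^*H^*(Y)\subset H^*_\alg(\tilde Z)$.
\end{enumerate}
\end{approxtheo}

\begin{proof}
Sufficiently close maps into $Y$ are homotopic, so (a) implies (b). It is clear
that (c) implies (d).

Assume (b). To prove (c) we may suppose that $f$ is stratified-regular. Let
$\varphi\from M\to X$ be regular, with $M$ compact and nonsingular. We may take
$M$ irreducible. The map $\psi=f\varphi$ is regular on a nonempty Zariski open
set $M^0$. Resolve the Zariski closure of the graph of $\psi|M^0$ in $M\times Y$.
This gives a resolution $\sigma\from\tilde M\to M$ and a regular map
$g\from\tilde M\to Y$ which agrees with $\psi\sigma$ on a nonempty Zariski open
set. That set is dense, so $g=\psi\sigma$. Since $\sigma$ is bijective over a
dense open subset of $M$, we have $\sigma_*[\tilde M]=[M]$. For $c\in H^*(Y)$ it
follows that
\[
\psi^*c\cap[M]=\sigma_*\bigl(g^*c\cap[\tilde M]\bigr).
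\]
This class is algebraic by \eqref{eq:Yalg}, (A2) and (A1). Thus (c) holds.

Assume (d), and let $Z\subset X$ be an irreducible subvariety. Apply proposition
\ref{propo:odd} below to $f\sigma$. For every $\delta>0$ it gives a regular map
$\pi\from Z'\to Z$ of odd degree and a regular map $g\from Z'\to Y$ with
$|g-f\pi|<\delta$. By proposition \ref{propo:descent}, for every $\varepsilon>0$
there is then a regular map into $Y$, defined on a nonempty Zariski open subset
of $Z$, which differs from $f$ by less than $\varepsilon$. As this holds for all
$Z$, proposition \ref{propo:attach} gives (a).
\end{proof}

\begin{coro}\label{coro:sphere}
Let $X$ be a compact variety and let $s$ be the generator of $H^p(S^p)$. A
continuous map $f\from X\to S^p$ is a uniform limit of stratified-regular maps
into $S^p$ if and only if $f^*s$ is algebraic.
\end{coro}

\begin{remark}
The necessity of conditions such as (c) is known \cite{K1,KK1}. Kucharz proved
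the equivalence of (a) and (b) for nonsingular $X$ and all uniformly rational
targets \cite{K3}. The new assertion is that (c) is sufficient.

For spheres, sufficiency was known in special cases, among them $X$ a sphere and
$X$ nonsingular of dimension $p$ \cite{K1,K2}. For nonsingular $X$ with
$\dim X<2p$ it can be obtained from Benoist's approximation theorem for
submanifolds \cite{Be} and the Pontryagin--Thom construction of \cite{K1,K2}. That
method approximates a fibre of $f$ by the nonsingular locus of a subvariety. Our
argument does not, and it leaves open the conjectures of \cite{KK3} on
approximating submanifolds in this way.
\end{remark}

\section{The algebraic bundle theorem}
\label{sec:bundle}

\begin{bundletheo}\label{theo:bundle}
Let $X$ be a compact variety. A topological $\F$-vector bundle $\xi$ of constant
rank over $X$ admits a stratified-algebraic structure if and only if all its
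Stiefel--Whitney classes are algebraic. The structure is then unique up to
isomorphism.
\end{bundletheo}

\begin{proof}
We may assume that the rank $k$ is positive. Write $\xi\cong f^*\gamma$ with
$f\from X\to G_k(\F^n)$ continuous. The ring $f^*H^*(G_k(\F^n))$ is generated by
the classes $w_i(\xi)$. If these are algebraic, then $f$ is homotopic to a
stratified-regular map $h$ by theorem \ref{theo:approx}, and $\xi\cong h^*\gamma$.
Conversely, if $\xi\cong h^*\gamma$ with $h$ stratified-regular, then theorem
\ref{theo:approx} applied to $h$ shows that the $w_i(\xi)$ are algebraic.

Uniqueness is proved in \cite{KK1}; here is the argument. A topological
isomorphism $h^*\gamma\to h'^*\gamma$ is given by a continuous matrix function
$T_0$ with $T_0=h'T_0h$. Let $T_1$ be a polynomial matrix close to $T_0$. By
compactness $T=h'T_1h$ is still an isomorphism on every fibre. Both $T$ and its
inverse $(T^*T+I-h)^{-1}T^*$ are stratified-regular.
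\end{proof}

\begin{remark}
For real line bundles over a nonsingular variety, the classical criterion says
that the bundle is algebraic exactly when $w_1$ is algebraic
\cite[Chapter 12]{BCR}. In higher rank no such criterion holds for algebraic
bundles. For instance, the nontrivial complex line bundles over $S^1\times S^1$
are not algebraic as complex bundles, although every mod $2$ class there is
algebraic \cite[Chapters 12, 13]{BCR}.

The closest earlier results are in \cite{KK1}. Kucharz and Kurdyka characterize
stratified-algebraic bundles by their behaviour under blowing up. They show that
every bundle over a product of spheres admits a stratified-algebraic structure,
and that an $\F$-bundle admits one if and only if the underlying real bundle
does. For bundles of constant rank, the last two statements are special cases of
theorem \ref{theo:bundle}.
\end{remark}

\section{Stratified $K$-theory}
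\label{sec:K}

Let $X$ be a compact variety. Let $K_\F(X)$ be the Grothendieck group of
topological $\F$-vector bundles of constant rank, and let $K_{\F,\str}(X)$ be that
of the stratified-algebraic ones. By the uniqueness in theorem \ref{theo:bundle},
the second group is a subgroup of the first. Put
\[
\Gamma_\F(X)=K_\F(X)/K_{\F,\str}(X).
\]
Let $r(n)$ be the least of the numbers $1,2,4,8,\dots$ for which
$d\cdot r(n)\geq n$.

\begin{finitetheo}\label{theo:finite}
Let $X$ be a compact variety of dimension $n$. Then
\[
K_{\F,\str}(X)=\{\,x\in K_\F(X) : w(x)\text{ is algebraic}\,\},
\]
and $\Gamma_\F(X)$ is a finite $2$-group. For every $\F$-vector bundle $\xi$ of
constant rank, the sum of $r(n)$ copies of $\xi$ admits a stratified-algebraic
structure. In particular $r(n)$ annihilates $\Gamma_\F(X)$.
\end{finitetheo}

\begin{proof}
The set $1+H^{>0}(X)$ is a finite $2$-group under the cup product, and its
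algebraic elements form a subgroup. The total Stiefel--Whitney class $w$ is a
homomorphism from $K_\F(X)$ to this group. Every $x\in K_\F(X)$ is the difference
of a bundle and a trivial bundle. So theorem \ref{theo:bundle} identifies
$K_{\F,\str}(X)$ with the preimage of the algebraic subgroup. Hence $\Gamma_\F(X)$
embeds in a finite $2$-group.

Put $r=r(n)$. Since $r$ is a power of $2$,
\[
w(\xi^{\oplus r})=1+\sum_{i\geq1}w_{di}(\xi)^r .
\]
Each term of the sum has degree at least $dr\geq n$. On a resolution of an
irreducible subvariety of $X$, such a term is zero or has top degree, so it is
algebraic by (A4). A classifying map of $\xi^{\oplus r}$ therefore satisfies
condition (d) of theorem \ref{theo:approx}.
\end{proof}

For $n\geq1$ define the higher groups by restriction to $X\times\{*\}$:
\begin{align*}
K_\F^{-n}(X)&=\ker\bigl(K_\F(X\times S^n)\to K_\F(X)\bigr),\\
K_{\F,\str}^{-n}(X)&=\ker\bigl(K_{\F,\str}(X\times S^n)\to K_{\F,\str}(X)\bigr).
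\end{align*}
The first is the usual topological group $\widetilde K_\F(S^n\wedge X_+)$.

\begin{periodtheo}\label{theo:period}
For every compact variety $X$ and every $n\geq9$,
\[
K_{\F,\str}^{-n}(X)=K_\F^{-n}(X).
\]
In this range stratified $K$-theory is therefore periodic, with period $8$ for
$\F=\R,\HH$ and period $2$ for $\F=\C$.
\end{periodtheo}

\begin{proof}
Atiyah and Hirzebruch \cite[Theorem 2]{AH} proved that every real vector bundle
over the $9$-fold suspension of a finite complex has total Stiefel--Whitney class
$1$. An element $x\in K_\F^{-n}(X)$ is pulled back from $S^n\wedge X_+$, so
$w(x)=1$. Now apply theorem \ref{theo:finite} to $X\times S^n$.
\end{proof}

\section{Covers of odd degree}
\label{sec:odd}

We now begin the proof that (d) implies (a) in theorem \ref{theo:approx}. This
section supplies the following statement.

\begin{propo}\label{propo:odd}
Let $M$ be a compact irreducible nonsingular variety, and let $f\from M\to Y$ be
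continuous with $f^*H^*(Y)\subset H^*_\alg(M)$. For every $\delta>0$ there are an
irreducible variety $M'$ and regular maps $\pi\from M'\to M$ and
$g\from M'\to Y$ such that $\pi$ has odd degree and $|g-f\pi|<\delta$ on $M'$.
\end{propo}

Let $W$ be a compact nonsingular variety. A class in the unoriented bordism group
$\mathfrak N_*(W)$ is \emph{algebraic} if it is represented by a regular map from
a compact nonsingular variety. We use the Nash--Tognoli theorem in the following
form, due to Benedetti--Tognoli and Akbulut--King; see \cite[Theorem 2.8.4]{AK}.

\begin{theo}\label{theo:tognoli}
Let $\varphi\from N\to W$ be a smooth map from a closed manifold, and suppose
that its bordism class is algebraic. Then there are a nonsingular variety $N'$, a
diffeomorphism $\tau\from N'\to N$ and a regular map $\varphi'\from N'\to W$ such
that $\varphi'\tau^{-1}$ is as close to $\varphi$ as we wish in the $C^1$
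topology.
\end{theo}

The next lemma is known (compare \cite{IS}). We include its short proof.

\begin{lemma}\label{lemma:bordism}
Let $\varphi\from N\to W$ be a smooth map from a closed manifold. Suppose that
$\varphi_*(w\cap[N])$ is algebraic for every monomial $w$ in the Stiefel--Whitney
classes of $N$, including $w=1$. Then the bordism class of $\varphi$ is algebraic.
\end{lemma}

\begin{proof}
The class $\varphi_*(w\cap[N])$ depends only on $w$ and on the bordism class $x$
of $\varphi$, and it is additive in $x$. Denote it by $w(x)$. If $x$ is
algebraic, then so is $w(x)$, by (A1)--(A3).

By (A1) and Thom's representability theorem, there are bordism classes
$x_j=[N_j\to W]$, $j\in J$, whose fundamental classes $b_j$ form a basis of
$H_*(W)$, together with a subset $J_0\subset J$ with the following property: the
$x_j$ with $j\in J_0$ are algebraic, and the corresponding $b_j$ form a basis of
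$H_*^\alg(W)$. The $x_j$ are a basis of $\mathfrak N_*(W)$ as a module over
$\mathfrak N_*$ \cite[\S17]{Co}. Write $x=\sum_j[P_j]x_j$. Every closed manifold
is bordant to a compact nonsingular variety \cite{Mi}, so
$x'=\sum_{j\in J_0}[P_j]x_j$ is algebraic. Thus $w(x-x')$ is algebraic for every
$w$.

Suppose that $x\neq x'$. Let $e$ be the least dimension of a nonzero $[P_j]$ with
$j\notin J_0$. Choose a monomial $w$ of degree $e$ whose characteristic number on
one of these manifolds of dimension $e$ is nonzero. By the Whitney sum formula,
$w([P_j]x_j)$ is zero if $\dim P_j>e$, and equals $w[P_j]\,b_j$ if $\dim P_j=e$.
So $w(x-x')$ is a nonzero combination of the $b_j$ with $j\notin J_0$. Such a
class is not algebraic, a contradiction.
\end{proof}

\begin{proof}[Proof of proposition \ref{propo:odd}]
After a small homotopy we may assume that $f$ is smooth. Put $W=M\times Y$ and
$\varphi=(\mathrm{id},f)\from M\to W$. Let $(y_i)$ be a homogeneous basis of
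$H_*(Y)$, with dual basis $(y_i^*)$. For a monomial $w$ in the Stiefel--Whitney
classes of $M$,
\[
\varphi_*(w\cap[M])=\sum_i\bigl((f^*y_i^*\cup w)\cap[M]\bigr)\times y_i .
\]
This class is algebraic by the hypothesis, \eqref{eq:Yalg} and (A1)--(A3). By
lemma \ref{lemma:bordism} and theorem \ref{theo:tognoli}, there are a nonsingular
variety $N'$, a diffeomorphism $\tau\from N'\to M$ and a regular map
$(\pi,g)\from N'\to M\times Y$ with $(\pi,g)\tau^{-1}$ arbitrarily $C^1$ close to
$\varphi$. If the approximation is close enough, then $\pi$ is a diffeomorphism
and $|g-f\pi|<\delta$.

Let $M_1,\dots,M_l$ be the irreducible components of $N'$. Each has the dimension
of $M$ and has Zariski dense image in $M$. Put $d_i=[\R(M_i):\R(M)]$. Replacing
$N'$ by the graph of $\pi$, we may assume that $\pi$ is the restriction of a
linear projection. Now pass to complex Zariski closures. The real points of $M$
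are Zariski dense in its closure, so there is a point $x\in M$ over which the
closure of each $M_i$ has exactly $d_i$ points. The nonreal ones occur in
conjugate pairs, and $\pi^{-1}(x)$ is a single point. Hence $d_1+\dots+d_l$ is
odd. Take $M'=M_i$ with $d_i$ odd.
\end{proof}

\section{Descent of quadratic inequalities}
\label{sec:descent}

In this section we remove the cover.

\begin{propo}\label{propo:descent}
Let $Z$ be a compact irreducible variety and let $f\from Z\to Y$ be continuous.
Suppose that for every $\delta>0$ there are an irreducible variety $Z'$, a
regular map $\pi\from Z'\to Z$ of odd degree, and a regular map $g\from Z'\to Y$
with $|g-f\pi|<\delta$. Then for every $\varepsilon>0$ there are a nonempty
Zariski open set $U\subset Z$ and a regular map $h\from U\to Y$ with
$|h-f|<\varepsilon$ on $U$.
\end{propo}

The proof uses three classical theorems. All fields have characteristic zero.

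\begin{enumerate}
\item[(Q1)] (Artin \cite[Chapter 6]{BCR}.) A rational function on an irreducible
variety which is nonnegative on a nonempty Zariski open subset is a sum of
squares of rational functions.
\item[(Q2)] (Springer \cite{Sp}.) An anisotropic quadratic form stays anisotropic
over every field extension of odd degree.
\item[(Q3)] (Amer--Brumer \cite{Br}, \cite[Theorem 17.14]{EKM}.) Two quadratic
forms $q_1,q_2$ on $K^N$ have a common nontrivial zero if and only if $q_1+tq_2$
has a nontrivial zero over $K(t)$.
\end{enumerate}

If $K\supset\R$ is formally real, then $K\otimes_\R\F$ is a division algebra whose
self-conjugate elements are those of $K$. The form $v^*v$ on its column vectors
is anisotropic.

\begin{lemma}\label{lemma:springer}
Let $K\subset K'$ be an extension of odd degree of formally real fields
containing $\R$. Put $D=K\otimes_\R\F$ and $D'=K'\otimes_\R\F$.
\begin{enumerate}
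\item[\rm(i)] If a nondegenerate hermitian form over $D$ has a totally isotropic
subspace of dimension $k$ over $D'$, then it has one over $D$.
\item[\rm(ii)] If two quadratic forms over $K$ have a common nontrivial zero over
$K'$, then they have one over $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the Witt decomposition, the form is an orthogonal sum of $i$ hyperbolic
planes and an anisotropic form $\Phi$, where $i$ is the largest dimension of a
totally isotropic subspace. The function $v\mapsto\Phi(v,v)$ is an anisotropic
quadratic form over $K$. It stays anisotropic over $K'$ by (Q2). So the same
decomposition is a Witt decomposition over $D'$, and $i\geq k$.

(ii) Apply (Q2) to $q_1+tq_2$ and the extension $K(t)\subset K'(t)$, and then use
(Q3).
\end{proof}

\begin{proof}[Proof of proposition \ref{propo:descent}]
Fix $\theta$ with $0<\theta<1/2$ and $5\theta/2<\varepsilon^2$. Choose $Z'$, $\pi$
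and $g$ for $\delta=\sqrt{\theta/2}$. Put $K=\R(Z)$ and $K'=\R(Z')$, and define
$D$ and $D'$ as in the lemma. Functions on $Z$ are regarded as functions on $Z'$
by means of $\pi$.

\medskip
\emph{The case $Y=G_k(\F^n)$.} By the Weierstrass theorem there is a hermitian
matrix $A$ with polynomial entries such that
\[
\bigl|A-\bigl(\theta I-(I-f)\bigr)\bigr|<\theta/4\quad\text{on }Z.
\]
The eigenvalues of $\theta I-(I-f)$ lie in $\{\theta,\theta-1\}$, so $A$ is
invertible at each point. For $x\in Z$ and every unit vector $v\in\F^n$ we have
\begin{equation}\label{eq:A}
\tfrac34\theta-|v-f(x)v|^2<v^*A(x)v<\tfrac54\theta-|v-f(x)v|^2 .
\end{equation}
By \eqref{eq:distance} and the left inequality, $A$ is positive definite on
$\im g$ at every point of $Z'$.

Regard $g$ as an idempotent matrix of rank $k$ over $D'$. Choose an
$A$-orthogonal basis $v_1,\dots,v_k$ of its image. Each function
$v_i^*Av_i\in K'$ is positive wherever $v_i$ is defined and nonzero. By (Q1) it is
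a sum of squares. Hence, for some $m$, there are vectors $y_1,\dots,y_k\in K'^m$
with disjoint supports such that $y_i^*y_i=v_i^*Av_i$. The vectors $(v_i,y_i)$
span a totally isotropic subspace of dimension $k$ for the form
\[
A\oplus(-I_m).
\]
This form is nondegenerate and is defined over $D$. By lemma
\ref{lemma:springer}(i) it has a totally isotropic subspace of dimension $k$ over
$D$. Write a basis of that subspace as the columns of a matrix $\binom BC$, where
$B$ has $n$ rows and $C$ has $m$ rows. Then
\begin{equation}\label{eq:BC}
B^*AB=C^*C .
\end{equation}

If $B\lambda=0$ with $\lambda\in D^k$, then $(C\lambda)^*C\lambda=0$. This gives
$C\lambda=0$ and hence $\lambda=0$. So $B$ is injective, and therefore $B^*B$ is
invertible. Let $U\subset Z$ be a nonempty Zariski open set on which $B$, $C$ and
$(B^*B)^{-1}$ are regular. Then
\[
h=B(B^*B)^{-1}B^*\from U\to G_k(\F^n)
\]
is regular, and $\im h(x)=\im B(x)$. By \eqref{eq:BC}, the form $A(x)$ is
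nonnegative on $\im h(x)$ for every $x\in U$. The right inequality in
\eqref{eq:A}, together with \eqref{eq:distance}, gives
$|h-f|^2<5\theta/4<\varepsilon^2$ on $U$.

\medskip
\emph{The case $Y=S^p$.} Choose a polynomial map $a\from Z\to\R^{p+1}$ with
$|a-f|<\theta/4$. On $Z'$ we have
$\langle f,g\rangle=1-\frac12|f-g|^2>1-\theta/4$, and hence
$\langle a,g\rangle>1-\theta$. By (Q1) the function
$\langle a,g\rangle-(1-\theta)$ is a sum of $m$ squares in $K'$, for some $m$.
Consider the following quadratic forms in $(u,z,y)\in K^{p+1}\oplus K\oplus K^m$:
\begin{align*}
q_1&=\langle u,u\rangle-z^2,\\
q_2&=z\langle a,u\rangle-(1-\theta)z^2-\langle y,y\rangle .
\end{align*}
They have a common zero over $K'$ with $u=g$ and $z=1$. By lemma
\ref{lemma:springer}(ii) they have a common nontrivial zero $(u,z,y)$ over $K$. If
$z$ were zero, then $u$ and $y$ would vanish too, because $K$ is formally real.
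So we may take $z=1$.

Let $U\subset Z$ be a nonempty Zariski open set on which $u$ and $y$ are regular,
and put $h=u|U$. The equation $q_1=0$ says that $h$ takes its values in $S^p$. The
equation $q_2=0$ gives $\langle a,h\rangle\geq1-\theta$. Therefore
$\langle f,h\rangle>1-5\theta/4$, that is, $|h-f|^2<5\theta/2<\varepsilon^2$.
\end{proof}

\begin{remark}
Describing a topological bundle as the positive part of a polynomial quadratic
form is a familiar device. It underlies Brumfiel's comparison of Witt rings with
$K$-theory \cite{Bf}. Here the sum of squares records the positivity as an
isotropy condition, and this allows the approximation itself to descend.
\end{remark}

\section{Attaching the strata}
\label{sec:attach}

The maps obtained in section \ref{sec:descent} need not extend continuously, and
those on different subvarieties need not agree. The next proposition repairs both
defects and completes the proof of theorem \ref{theo:approx}. It is a variant of
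the gluing arguments of \cite{KK1,K3}.

\begin{propo}\label{propo:attach}
Let $X$ be a compact variety and let $f\from X\to Y$ be continuous. Suppose that
for every irreducible subvariety $Z\subset X$ and every $\varepsilon>0$ there are
a nonempty Zariski open set $U\subset Z$ and a regular map $h\from U\to Y$ with
$|h-f|<\varepsilon$ on $U$. Then $f$ is a uniform limit of stratified-regular maps
$X\to Y$.
\end{propo}

We need a rational substitute for the retraction of a tubular neighbourhood of
$Y$. It is allowed to depend on a nearby point of $Y$.

\begin{lemma}\label{lemma:rho}
There are a Zariski open set $\Omega\subset Y\times E$, containing all pairs
$(y,v)$ with $|y-v|\leq1/2$, and a regular map $\rho\from\Omega\to Y$ such that
\[
\rho(y,v)=v\quad\text{whenever $v\in Y$ and $|y-v|\leq1/2$.}
\]
\end{lemma}

\begin{proof}
For the sphere, let $\rho(y,v)$ be the second point in which the line through
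$-y$ and $v$ meets $S^p$:
\[
\rho(y,v)=-y+2\,\frac{\langle y,y+v\rangle}{|y+v|^2}\,(y+v).
\]
This is regular for $v\neq-y$, and it equals $v$ if $|v|=1$.

For the Grassmannian, let $\Omega$ consist of the pairs $(P,Q)$ such that $Q$ is
injective on $\im P$. Let $\rho(P,Q)$ be the orthogonal projection onto
$Q(\im P)$:
\[
\rho(P,Q)=QP\,(PQ^*QP+I-P)^{-1}\,PQ^* .
\]
If $|P-Q|\leq1/2$, then $(P,Q)\in\Omega$. If in addition $Q\in G_k(\F^n)$, then
$Q(\im P)=\im Q$, and so $\rho(P,Q)=Q$.
\end{proof}

\begin{proof}[Proof of proposition \ref{propo:attach}]
We show by Noetherian induction that $f|W$ is a uniform limit of
stratified-regular maps into $Y$, for every subvariety $W\subset X$. Let $W$ be
nonempty, and assume the assertion for all its proper subvarieties.

Let $\varepsilon>0$. The map $\rho$ is uniformly continuous on the compact set
where $|y-v|\leq1/2$, and $\rho(y,y)=y$. So there is a $\delta>0$, smaller than
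both $1/10$ and $\varepsilon/2$, such that
\begin{equation}\label{eq:delta}
|\rho(y,v)-y|<\varepsilon/2\quad\text{whenever }|y-v|\leq5\delta .
\end{equation}
Apply the hypothesis to an irreducible component of $W$, and remove the other
components. We obtain a nonempty Zariski open set $U\subset W$ and a regular map
$h_U\from U\to Y$ with $|h_U-f|<\delta$. If $U=W$ we are done. Otherwise put
$W'=W\minus U$. By induction there is a stratified-regular map $h'\from W'\to Y$
with $|h'-f|<\delta$.

We first extend $h'$ to a map into $E$ which stays close to $f$. By theorem
\ref{theo:KN}, $h'$ has a stratified-regular extension $H_1\from W\to E$. Choose a
polynomial map $a\from W\to E$ with $|a-f|<\delta$, and a polynomial $q\geq0$ whose
zero set in $W$ is $W'$. For a constant $c>0$ put
\[
H=a+\frac{H_1-a}{1+cq}.
\]
This map is stratified-regular and equals $h'$ on $W'$. We have $|H_1-a|<2\delta$
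on an open neighbourhood of $W'$, and $q$ is bounded away from zero outside that
neighbourhood. For large $c$, therefore, $|H-a|<2\delta$ on all of $W$. It follows
that $|H-h_U|<4\delta$ on $U$.

Now define $h\from W\to Y$ by
\[
h(x)=\begin{cases}
\rho\bigl(h_U(x),H(x)\bigr)&\text{if }x\in U,\\
h'(x)&\text{if }x\in W'.
\end{cases}
\]
By \eqref{eq:delta} we have $|h-f|<\varepsilon$ on $W$.

The map $h$ is continuous on the open set $U$, and its restriction to $W'$ is
continuous. Suppose that $x\in U$ tends to $z\in W'$. Then $H(x)$ tends to the
point $H(z)=h'(z)$ of $Y$. In particular $|H(z)-h_U(x)|\leq5\delta$ for $x$ near
$z$, and so lemma \ref{lemma:rho} gives $\rho(h_U(x),H(z))=h(z)$. Hence
\[
|h(x)-h(z)|=\bigl|\rho(h_U(x),H(x))-\rho(h_U(x),H(z))\bigr| .
\]
This tends to zero by the uniform continuity of $\rho$, whether or not $h_U(x)$
has a limit. So $h$ is continuous.

Finally, an irreducible subvariety of $W$ either lies in $W'$ or meets $U$ in a
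nonempty Zariski open set. In both cases $h$ is regular on a nonempty Zariski open
subset of it. Thus $h$ is stratified-regular.
\end{proof}

\section{Examples}
\label{sec:examples}

\begin{example}
Let $X$ be a compact nonsingular variety with $H^*_\alg(X)=H^*(X)$, for instance
a product of spheres and of real, complex or quaternionic Grassmannians. Then
every bundle of constant rank over $X$ admits a stratified-algebraic structure,
and every map from $X$ to a sphere is a uniform limit of stratified-regular maps.
\end{example}

The remaining examples use the curve
\[
C=\{\,(x,y)\in\R^2 : y^2=(x^2-1)(4-x^2)\,\}.
\]
It is compact, nonsingular and irreducible, and it consists of two circles $C_1$
and $C_2$. Thus $H_1^\alg(C)$ is generated by $[C_1]+[C_2]$, and $[C_1]$ is not
algebraic.

Let $N$ be a connected compact nonsingular variety of dimension $m\geq1$. For a
bundle $\eta$ over $N$, let $\hat\eta$ be the bundle over $C\times N$ which is
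pulled back from $\eta$ over $C_1\times N$ and is trivial, of the same rank, over
$C_2\times N$.

\begin{lemma}\label{lemma:example}
If $w_m(\eta)\neq0$, then $w_m(\hat\eta)$ is not algebraic.
\end{lemma}

\begin{proof}
This class is Poincar\'e dual to $[C_1\times\{*\}]$, whose image in $H_1(C)$ is
$[C_1]$. Now use (A1).
\end{proof}

\begin{example}
The exponent $r(n)$ in theorem \ref{theo:finite} is the best possible for every
$n$ and every $\F$. Suppose that $r(n)\geq2$, and put $r=r(n)/2$, so that $dr<n$.
Let $\gamma$ be the tautological line bundle over $N=\F P^r$. Then
$w_{dr}(\gamma^{\oplus r})\neq0$. Let $\xi$ be the pull-back of $\hat\gamma$ to the
$n$-dimensional variety
\[
X=C\times\F P^r\times(S^1)^{n-dr-1}.
\]
Restricting to $C\times\F P^r$ and using lemma \ref{lemma:example}, we see that
$w(\xi^{\oplus r})$ is not algebraic. So the class of $\xi$ in $\Gamma_\F(X)$ has
order exactly $r(n)$.
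\end{example}

\begin{example}
For $\F=\R$, the bound $n\geq9$ in theorem \ref{theo:period} cannot be lowered.
Let $\eta$ be the octonionic Hopf bundle over $S^8$, for which $w_8(\eta)\neq0$.
The class $[\hat\eta]-8$ lies in $K_\R^{-8}(C)$. By lemma \ref{lemma:example} it
does not lie in $K_{\R,\str}^{-8}(C)$.
\end{example}

\begin{thebibliography}{99}

\bibitem{AK} S.~Akbulut and H.~King, \emph{Topology of real algebraic sets},
MSRI Publ. 25, Springer, 1992.

\bibitem{AH} M.~F.~Atiyah and F.~Hirzebruch, Bott periodicity and the
parallelizability of the spheres, \emph{Proc. Cambridge Philos. Soc.} 57 (1961),
223--226.

\bibitem{BF1} H.-J.~Baues and D.~L.~Ferrario, Stratified fibre bundles,
\emph{Forum Math.} 16 (2004), 865--902.

\bibitem{BF2} H.-J.~Baues and D.~L.~Ferrario, $K$-theory of stratified vector
bundles, \emph{$K$-Theory} 28 (2003), 259--284.

\bibitem{Be} O.~Benoist, On the subvarieties with nonsingular real loci of a real
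algebraic variety, \emph{Geom. Topol.} 28 (2024).

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry},
Springer, 1998.

\bibitem{BH} A.~Borel and A.~Haefliger, La classe d'homologie fondamentale d'un
espace analytique, \emph{Bull. Soc. Math. France} 89 (1961), 461--513.

\bibitem{Br} A.~Brumer, Remarques sur les couples de formes quadratiques,
\emph{C. R. Acad. Sci. Paris S\'er. A} 286 (1978), 679--681.

\bibitem{Bf} G.~W.~Brumfiel, Witt rings and $K$-theory, \emph{Rocky Mountain J.
Math.} 14 (1984), 733--765.

\bibitem{Co} P.~E.~Conner, \emph{Differentiable periodic maps}, second edition,
Lecture Notes in Math. 738, Springer, 1979.

\bibitem{EKM} R.~Elman, N.~Karpenko and A.~Merkurjev, \emph{The algebraic and
geometric theory of quadratic forms}, AMS Colloq. Publ. 56, 2008.

\bibitem{FHMM} G.~Fichou, J.~Huisman, F.~Mangolte and J.-P.~Monnier, Fonctions
r\'egulues, \emph{J. Reine Angew. Math.} 718 (2016), 103--151.

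\bibitem{Hi} H.~Hironaka, Resolution of singularities of an algebraic variety
over a field of characteristic zero, \emph{Ann. of Math.} 79 (1964), 109--326.

\bibitem{IS} F.~Ischebeck and H.-W.~Sch\"ulting, Rational and homological
equivalence for real cycles, \emph{Invent. Math.} 94 (1988), 307--316.

\bibitem{KN} J.~Koll\'ar and K.~Nowak, Continuous rational functions on real and
$p$-adic varieties, \emph{Math. Z.} 279 (2015), 85--97.

\bibitem{K1} W.~Kucharz, Rational maps in real algebraic geometry, \emph{Adv.
Geom.} 9 (2009), 517--539.

\bibitem{K2} W.~Kucharz, Approximation by continuous rational maps into spheres,
\emph{J. Eur. Math. Soc.} 16 (2014), 1555--1569.

\bibitem{K3} W.~Kucharz, Approximation and homotopy in regulous geometry,
\emph{Compos. Math.} 160 (2024), 1--20.

\bibitem{KK1} W.~Kucharz and K.~Kurdyka, Stratified-algebraic vector bundles,
\emph{J. Reine Angew. Math.} 745 (2018), 105--154.

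\bibitem{KK2} W.~Kucharz and K.~Kurdyka, Comparison of stratified-algebraic and
topological $K$-theory, \emph{J. Singul.} 22 (2020), 321--341.

\bibitem{KK3} W.~Kucharz and K.~Kurdyka, Some conjectures on continuous rational
maps into spheres, \emph{Topology Appl.} 208 (2016), 17--29.

\bibitem{Mi} J.~Milnor, On the Stiefel--Whitney numbers of complex manifolds and
of spin manifolds, \emph{Topology} 3 (1965), 223--230.

\bibitem{Sp} T.~A.~Springer, Sur les formes quadratiques d'indice z\'ero,
\emph{C. R. Acad. Sci. Paris} 234 (1952), 1517--1519.

\end{thebibliography}

\end{document}
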